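\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newcommand{\mh}{{\mathcal H}}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cc}{\mathbb C}
\newcommand{\ee}{\mathbb E}
\newcommand{\bs}{{\bf S}}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\End}{\mathrm{End}\,}
\newcommand{\tr}{\mathrm{Tr}\,}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}\,}

\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Spectral gap in Heisenberg ladders\\ with an even number of legs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We prove that the antiferromagnetic Heisenberg ladder
with an even number of legs has a non-degenerate ground state and a
spectral gap bounded below uniformly in its length. The even number of
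legs, the spin and the ratio of the couplings are arbitrary, and no
numerical input is used. We first represent a mirror symmetric ladder
exactly as a classical two-dimensional gauge model with positive
weights. This implies that its spin correlations decay faster than any
power, and for the antiferromagnet such a decay implies a gap.

\section{Introduction and results}

The Heisenberg antiferromagnet on a strip of the square lattice is
believed to be gapped whenever the number of legs is even
\cite{RGS,WNS,DR}. This is the ladder version of Haldane's conjecture
\cite{Ha,Si}. The gap should be exponentially small in the product of
the width and the spin \cite{Ch}. For an odd number of legs and
half-odd-integer spin, a unique gapped ground state is excluded by the
Lieb--Schultz--Mattis argument \cite{AL}.

For even widths two rigorous methods are available. If the rung
coupling is large enough, depending on the width and the spin, then
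the ladder is a weak perturbation of a classical model, and the gap
follows from \cite{KT,Y}. Yarotsky \cite{Y} also showed, using its
explicit ground state, that the AKLT chain becomes such a perturbation
at a large scale, and suggested that non-critical systems behave in
this way in general. The second method is the computer-assisted
argument by which OpenAI obtained the gap of the spin-1 chain
\cite{O1} (see \cite{Gr} for extensions). Lu \cite{Lu} applied it to
the two-leg spin-$\frac12$ ladder with coupling ratio 4. It needs a
separate finite computation for each model. In this paper we prove the
conjecture for all even widths, all spins and all couplings.

We view the ladder as two halves which are mirror images of each
other. Fix a spin $s\in\{\frac12,1,\ldots\}$ and an integer $m\ge1$.
For $x\in\zz_L$, $L\ge3$, and $i=1,\ldots,m$, let $\bs_{x,i}$ and
$\bs'_{x,i}$ be spin-$s$ vectors. The spins with a given $x$ form the
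{\it column} $x$. The Hamiltonian is
\begin{equation}\label{ham}
\begin{split}
H&=h+h'+\sum_{x,i}J^0_i\,\bs_{x,i}\cdot\bs'_{x,i},\\
h&=\sum_{x,i}J^\parallel_{x,i}\,\bs_{x,i}\cdot\bs_{x+1,i}
+\sum_x\sum_{i<j}J^\perp_{ij}\,\bs_{x,i}\cdot\bs_{x,j},
\end{split}
\end{equation}
where $h'$ is $h$ with all spins primed. The couplings are real,
$|J^\parallel_{x,i}|\le J$, and $J^0_i\ge0$. Leg couplings may vanish,
so open ladders are included. A leg $i$ with $J_i^0>0$ is called {\it
central}. We assume that for every non-central leg $i$ there is a leg
$j<i$ such that
\begin{equation}\label{force}
J^\perp_{ji}\ne0,\qquad J^\perp_{jk}=0\ \text{ for all }k>i.
\end{equation}
All constants below may depend on $s,m,J,J^\perp,J^0$. They do not
depend on $L$, on the temperature, or on the individual
$J^\parallel_{x,i}$.

{\bf Example 1} (planar ladders). Let $J_1^0=J^\perp_{i,i+1}=J_\perp>0$,
let the other rung couplings vanish, and let $J^\parallel_{x,i}=J>0$.
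This is the usual Heisenberg antiferromagnet with $2m$ legs. Only the
leg $i=1$ is central, and (\ref{force}) holds with $j=i-1$.

{\bf Example 2.} Adding $J_m^0>0$ gives a tube of circumference $2m$.
Bars of the cubic lattice with cross-section $w\times 2w'$ are also
covered: number the legs in the order of their distance from the
mirror.

Our first result is a classical representation. For an integer inverse
temperature $\beta\ge3$ consider the torus $\zz_L\times\zz_\beta$, with
edges oriented in the positive directions. A gauge field $B$ assigns
$B_e\in SU(2)$ to each edge $e=(z,z')$, and gauge transformations act
by $B^g_e=g_{z'}B_eg_z^{-1}$. For $z=(x,n)$ let $\bs(z)$ be any one of
the spins of column $x$, primed or not, at imaginary time $n$. Brackets
denote time-ordered Gibbs expectations, $dB$ is the Haar measure, and
$\Ad(g)\in SO(3)$ is the rotation corresponding to $g$.

\begin{theor}
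There are a constant $C$ and a smooth, strictly positive, conjugation
invariant probability density $p$ on $SU(2)$, both independent of $L$
and $\beta$, with the following properties.

1) There is a continuous gauge invariant function $W(B)\ge0$ with
$\int W(B)\prod_ep(B_e)\,dB=1$.

2) For any two spins $\bs(z),\widetilde\bs(z')$ with $z\ne z'$ there is
a continuous $3\times3$ matrix function $\widehat W(B)$ such that
$$\langle S^a(z)\widetilde S^b(z')\rangle
=\int \widehat W^{ab}(B)\prod_ep(B_e)\,dB,\qquad
|\widehat W^{ab}|\le CW,$$
and $\widehat W(B^g)=\Ad(g_z)\widehat W(B)\Ad(g_{z'})^T$.
\end{theor}

The weight $W$ is non-local, but it is constant on gauge orbits. On
each orbit we therefore have a classical nearest-neighbor model with a
non-abelian symmetry. This leads to the next theorem, in which
$J^\parallel$ and $J^\perp$ may have any signs.

\begin{theor}
For every $k$ there is $C_k$ such that, for $z\ne z'$,
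$$|\langle S^a(z)\widetilde S^b(z')\rangle|\le
C_k\min\{\dist(z,z'),L,\beta\}^{-k}.$$
\end{theor}

Our main result concerns the antiferromagnet.

\begin{theor}
Suppose that all couplings in (\ref{ham}) are non-negative, that the
graph of $J^\perp$ on $\{1,\ldots,m\}$ is connected and bipartite, and
that $L$ is even or the ladder is open. Then:

1) The ground state is non-degenerate, and the rest of the spectrum is
separated from it by a gap $\ge\gamma$, where $\gamma>0$ does not depend
on $L$.

2) The truncated ground state correlations of all local observables
decay exponentially, uniformly in $L$.

3) If $J^\parallel_{x,i}$ does not depend on $x$, the ground states of
open ladders have a thermodynamic limit. It is the image, under a
quasi-local automorphism, of the product of the singlet ground states
of the columns.
\end{theor}

In particular, every ladder of Example 1 is gapped, and lies in the
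same phase as the classical model to which it reduces at $J=0$.

{\bf Remark.} The mirror is essential. We prove nothing about a single
chain of integer spin, or about integer spin ladders with an odd number
of legs. We also make no attempt to obtain the predicted size of
$\gamma$.

The main new step is Theorem 1. The rungs crossing the mirror act on
one half of the ladder as a noise, which touches only the central legs.
We show that any local operator, on any leg, can be replaced {\it
exactly} by a quasi-local operation on this noise (Lemma 4). This is an
analog of the injectivity of a tensor network. Condition (\ref{force})
is the controllability condition of \cite{BBBG}.

Theorem 2 uses spin waves on many scales and the non-commutativity of
rotations. This mechanism is due to OpenAI's work on the classical
$O(n)$ model \cite{O2}; see also \cite{DHY}, and \cite{Os} for decay
faster than any power in the $\mathbb{RP}^2$ model. We need it for
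arbitrarily frustrated couplings and give a complete proof. Theorem 3
uses a Lee--Yang type property of the Heisenberg propagator, which goes
back to \cite{SF} and gives a gap in an external field \cite{RT,BGLW}.
We combine it with an exchange inequality from \cite{ALOVV} to get a
criterion at zero field.

\section{Proof of Theorem 1}

Let $V_x$ be the space of the unprimed spins of column $x$, let
$\mh=\otimes_xV_x$, and let $\pi_x$ be the representation of
$SL_2(\cc)$ on $V_x$ generated by the total spin. As is usual in
arguments with reflection positivity \cite{DLS}, we identify the
Hilbert space of the ladder with $\End\mh$, so that $\bs$ acts by
$X\mapsto\bs X$ and $\bs'$ by $X\mapsto-X\bs$. For $b\in SL_2(\cc)^L$
let $h(b)$ be obtained from $h$ by conjugating the terms that join
columns $x$ and $x+1$ by $\pi_{x+1}(b_x)$. Put
\begin{align*}
\mathcal L(b)X&=-h(b)X-Xh(b)+\sum_{x,i}J_i^0
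\Bigl(\sum_aS^a_{x,i}XS^a_{x,i}-s(s+1)X\Bigr),\\
\mathcal R(c)X&=\pi(c)X\pi(c)^{-1},\qquad\pi(c)=\otimes_x\pi_x(c_x).
\end{align*}
Then $\mathcal L(1)=-H-\mathrm{const}$. Conjugation of $\mathcal L(b)$
by $\mathcal R(g)$ replaces $b_x$ by $g_{x+1}b_xg_x^{-1}$.

Given an $SL_2(\cc)$-valued field $B$, let $b_n$ be its values on the
spatial edges at time $n$, and $c_n$ its values on the edges from time
$n$ to $n+1$. Define
$$Z(B)=\tr\prod_n\mathcal R(c_n)e^{\mathcal L(b_n)},$$
with later times on the left. Define $\widehat Z^{ab}(B)$ by inserting
the two spin components in this product, a spin at time $n$ being
placed between $\mathcal R(c_n)$ and $e^{\mathcal L(b_n)}$. Then $Z$ is
gauge invariant and $\widehat Z$ transforms as in Theorem 1.

Fix a small $\sigma>0$. Let $\nu$ be the law of
$v\,\mathrm{diag}(e^\sigma,e^{-\sigma})v^{-1}$, with $v$ uniform in
$SU(2)$. It is invariant under $a\mapsto a^{-1}$. The $\nu$-average of
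the $n$-dimensional irreducible representation is the scalar
$\sinh n\sigma/(n\sinh\sigma)$, whose reciprocal equals
\begin{equation}\label{phat}
\prod_{k\ge1}\bigl(1+(n^2-1)t_k\bigr)^{-1},\qquad
t_k=\frac{\sigma^2}{\sigma^2+\pi^2k^2}.
\end{equation}
The numbers $n^2-1$ are the eigenvalues of minus the Laplacian on
$SU(2)$. Hence (\ref{phat}) are the Fourier multipliers of the heat
kernel averaged over the random time $\sum_kt_k\tau_k$, with
independent standard exponential $\tau_k$. Let $p$ be this average. It
is conjugation invariant and strictly positive, and it is smooth
because (\ref{phat}) decays exponentially. By construction
$\iint f(ua)p(u)\,du\,\nu(da)=f(1)$ for polynomials $f$, and so for
their locally uniform limits. We set
$$W(B)=Z(1)^{-1}\int Z(Ba)\prod_e\nu(da_e),\qquad (Ba)_e=B_ea_e,$$
and define $\widehat W$ from $\widehat Z$ in the same way. All claims
of the theorem now hold, except possibly $W\ge0$ and
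$|\widehat W^{ab}|\le CW$.

For operators $O_x$ on $V_x$ with $\|O_x\|\le s$, let
$\mathcal O_xX=X+\sigma(O_xX+XO_x^*)$. We will show that, for $\sigma$
small enough and all $b\in SU(2)^L$, the map
\begin{equation}\label{phi}
\Phi=\int\mathcal R(a')\Bigl(\prod_x\mathcal O_x\Bigr)
e^{\mathcal L(ba)}\prod_x\nu(da_x)\nu(da'_x)
\end{equation}
is completely positive. This suffices. A product of completely positive
maps has non-negative trace, so $O_x=0$ gives $W\ge0$. Next take $\pm
O$ at $z$ and $\pm\widetilde O$ at $z'$. The four resulting traces are
non-negative, so the term bilinear in $O,\widetilde O$ is at most
$\sigma^{-2}W$ in modulus. The choices $O=S^a$ and $O=iS^a$ insert
$S^a-S'^a$ and $i(S^a+S'^a)$, and we obtain $|\widehat W^{ab}|\le CW$.

\medskip
We write $e^{\mathcal L}$ as an average over a noise. Take independent
Brownian motions $\xi^a_{x,i}(t)$, $t\in[0,1]$, for the central legs.
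Let $K(t,t')$ be the propagator of the Stratonovich equation
$$dK=\Bigl(-h\,dt+\sqrt{-1}\sum_{x,i,a}\sqrt{J_i^0}\,
S^a_{x,i}\circ d\xi^a_{x,i}\Bigr)K,$$
and write $K=K(1,0)$, or $K[h]$ if $h$ needs to be shown. For $h=0$ the
propagator is a product $U=\otimes_xU_x$ of unitary rotations. In
general $U(t,0)^{-1}K(t,0)$ solves the ordinary differential equation
with generator $-U^{-1}hU$. For unitary $b$ and Hermitian $a$ we have
$h(ba)^*=h(ba^{-1})$, and It\^o's formula gives
\begin{equation}\label{ito}
e^{\mathcal L(ba)}X=\ee\bigl(K[h(ba)]\,X\,K[h(ba^{-1})]^*\bigr).
\end{equation}

In Lemmas 1, 3 and 4 the operator $h$ has the rung terms of
(\ref{ham}) and leg terms $\bs_{x,i}\cdot\Gamma_{x,i}\bs_{x+1,i}$. Here
$\Gamma_{x,i}$ are arbitrary complex matrices of norm at most $10J$.
The chain of columns may be a ring or open. An {\it arc} is a set of
consecutive columns, possibly the whole chain. For a set $D$ of
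columns, $D+j$ is its $j$-neighborhood.

Let $\mathcal N=\otimes_x\mathcal N_x$ be the $L^2$ space of the noise,
so that $K\in\mathcal N\otimes\End\mh$. In each $\End V_x$ fix the
clock-and-shift basis. It consists of unitaries, contains ${\bf1}$, and
is closed under multiplication up to phases. Tensor products of basis
elements are called {\it strings}. An {\it expression on $D$} is a sum
$$\sE=\sum_P\sT_PP,\qquad\text{of size}\quad|\sE|=\sum_P\|\sT_P\|.$$
Here $P$ runs over the strings supported in $D$, and $\sT_P$ is a
bounded operator on $\otimes_{x\in D}\mathcal N_x$ which depends,
measurably, only on the matrices $\Gamma$ inside $D$. Expressions act
on $\mathcal N\otimes\End\mh$, the strings acting by left
multiplication. The size is submultiplicative. An expression with only
the term $P={\bf1}$ is a {\it noise operator}; it commutes with all
strings. A random operator $O(\xi)$ on $D$ that depends only on the
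noise and the matrices $\Gamma$ in $D$ is an expression of size at most
$C^{|D|}\sup\|O\|$.

We need two standard facts. The first is a form of Araki's estimate
\cite{Ar}.

\begin{lemma}
Let $D=\{x,x+1\}$ and let $O$ act on $D$. Let $K,K'$ be driven by the
same noise, with generators that differ at most on the bond $D$. Then
$K(t,t')OK'(t,t')^{-1}=\sum_{j\ge0}\sE_j$, where $\sE_j$ is an
expression on $D+j$ and $|\sE_j|\le\|O\|C^{j+1}/j!$.
\end{lemma}

\begin{proof}
Pass to the frame rotating with $U$, which changes neither norms nor
supports. Let $F_j$ be the left-hand side computed with only the terms
$h_{(j)},h'_{(j)}$ inside $D+j$, and let $\sE_j=F_j-F_{j-1}$,
$F_{-1}=0$. The operator $v_j=h_{(j)}-h_{(j-1)}$ has norm at most $C$
and commutes with $F_{j-2}$. So for $j\ge1$
$$\partial_t\sE_j=-h_{(j)}\sE_j+\sE_jh'_{(j)}-[v_j,\sE_{j-1}],$$
with zero initial value. By induction
$\|\sE_j\|\le\|O\|e^{C(j+1)(t-t')}(C(t-t'))^j/j!$.
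\end{proof}

\begin{lemma}
Let $w_\gamma$ be bounded operators on a Banach space, indexed by
non-empty sets of columns, and commuting for disjoint sets. Suppose
that $\sum_{\gamma\ni x}2^{|\gamma|}\|w_\gamma\|\le\frac12$ for all
$x$. Let $R_\Lambda$ be the sum of $\prod w_\gamma$ over all families
of disjoint subsets of $\Lambda$, including the empty family. Then
$R_\Lambda$ is invertible and $\|R_\Lambda^{\pm1}\|\le2^{|\Lambda|}$.
If the $w_\gamma$ are self-adjoint operators on a Hilbert space, then
$R_\Lambda\ge0$.
\end{lemma}

\begin{proof}
For $x\in\Lambda$ we have
\begin{equation}\label{rec}
R_\Lambda=R_{\Lambda\setminus x}
+\sum_{x\in\gamma\subset\Lambda}R_{\Lambda\setminus\gamma}w_\gamma.
\end{equation}
We claim that $\|R_{\Lambda\setminus x}^{-1}R_\Lambda-{\bf1}\|\le
\frac12$. If this is known for smaller sets, then telescoping gives
$\|R_{\Lambda\setminus x}^{-1}R_{\Lambda\setminus\gamma}\|\le
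2^{|\gamma|}$, and the claim follows from (\ref{rec}). It implies the
norm bounds. In the self-adjoint case $R_\Lambda$ remains self-adjoint
and invertible when all $w_\gamma$ are multiplied by $t\in[0,1]$. Hence
it is positive.
\end{proof}

Now we replace a string by a noise operator, at first approximately.

\begin{lemma}
There are constants $C,\rho$ with the following property. Let $D$ be a
union of one or two arcs, $P$ a string on $D$, $N\ge0$ and
$\lambda\ge2$. Then
$$PK=\sT K+\sum_{j>N}\sE_jK,$$
where $\sT$ is a noise operator on $D+(N+\rho)$, $\sE_j$ is an
expression on $D+j$, and
$$\|\sT\|\le\lambda^{C(|D|+N)},\qquad|\sE_j|\le C^{|D|+j}\lambda^{-j}.$$
If $D$ is the whole chain, all $\sE_j$ vanish.
\end{lemma}

\begin{proof}
{\it Generators.} We call $Y=\ad_h^k(S^a_{y,i})$, with $i$ central, a
generator. We claim that for some $\rho$ every operator on $V_x$ of
norm $\le1$ is a polynomial, with bounded degree and coefficients, in
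generators with $|y-x|+k\le\rho$. These generators are supported in the
{\it block} $x+\rho=\{y:|y-x|\le\rho\}$.

It is enough to obtain the spins, and we use induction on the leg $i$.
Let $i$ be non-central and let $j$ be as in (\ref{force}). By the
Leibniz rule, $[h,\bs_{x,j}]$ is a polynomial in generators. It equals
a non-zero multiple of $\bs_{x,j}\times\bs_{x,i}$ plus bilinear terms
in spins of legs smaller than $i$. So we obtain
$\bs_{x,j}\times\bs_{x,i}$. Commuting once or twice with components of
$\bs_{x,j}$ gives all products $S^a_{x,j}S^b_{x,i}$. Finally,
$\sum_aS^a_{x,j}S^a_{x,j}S^b_{x,i}=s(s+1)S^b_{x,i}$.

{\it Probes.} Color the columns with $4\rho+1$ colors so that blocks of
equal color are disjoint. Fix a small $\delta$ and assign to the colors
consecutive time windows of length $\delta$, filling an interval
$[t_*,1]$. Let $[t_x-\delta,t_x]$ be the window of $x$. The regions
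$\Delta_x=(x+\rho)\times(t_x-\delta,t_x)$ are disjoint.

Consider a monomial $Y_q\cdots Y_1$, where $Y_r=\ad_h^{k_r}S_r$ are
generators in the block of $x$. Let $\xi_r$ be the Brownian motion
driving $S_r$. Take smooth probability densities $f_1,\ldots,f_q$ with
disjoint supports, placed in this order inside the window, and obtained
by rescaling fixed bumps. The noise operator
\begin{equation}\label{probe}
F\mapsto\ee_{\Delta_x}\Bigl(F\prod_r\int f_r^{(k_r)}d\xi_r\Bigr),
\end{equation}
where $\ee_{\Delta_x}$ integrates out the increments in $\Delta_x$, has
norm at most $\delta^{-C}$.

Apply it to $K$. By the Cameron--Martin formula we get the propagator
in which the noise in $\Delta_x$ is switched off and each $S_r$ is
inserted at a time integrated against $f_r^{(k_r)}$. There is also a
scalar factor, bounded above and below, which we divide out. If an
operator $Y$ supported in the block is inserted at a time $t$ in the
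window, the derivative in $t$ is the insertion of $[h,Y]$, since $Y$
commutes with the remaining noise. Integration by parts therefore
replaces $S_r$ by $Y_r$ and $f_r^{(k_r)}$ by $f_r$, up to a sign. The
same holds if operators (\ref{probe}) for several columns are applied
together.

Let $Q=\otimes Q_x$ be a string. For each $x$ with $Q_x\ne{\bf1}$,
write
\begin{equation}\label{target}
U_x(1,t_x)^{-1}Q_xU_x(1,t_x)\prod_{y\in x+\rho}U_y(t_x,t_x-\delta)
\end{equation}
as a polynomial in generators. Its coefficients are bounded functions
of the noise in the block. Choose one monomial for each such $x$, apply
the operators (\ref{probe}), then multiply by the coefficients, and sum
over the choices. This defines a noise operator $\sT_Q$ on
$\supp Q+\rho$ with $\|\sT_Q\|\le\delta^{-C|\supp Q|}$, and
$$\sT_QK=R(Q)K,\qquad R(Q)=K_Q\,K(1,t_*)^{-1}.$$
Here $K_Q$ is the propagator from $t_*$ to $1$ in which the noise in
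each of these regions $\Delta_x$ is replaced by the time-averaged
insertion of the polynomial. We call this insertion a {\it probe}. The
sum of the norms of its terms is at most $C$, independently of
$\delta$. For fixed $\xi$ we extend $R$ to a linear map on $\End\mh$.

{\it Expansion of $R$.} Write $h=\sum h_x$ with $h_x$ on $\{x,x+1\}$.
Expand both propagators in $R(Q)$ in Dyson series in $h$, leaving the
probes as they are. Let $w_\Xi(Q)$ be the sum of the terms which
contain exactly the $h_x$ with $x\in\Xi$. By the choice of
(\ref{target}), $w_\varnothing$ is the identity map.

Put $\overline\Xi=\Xi+(2\rho+1)$. Suppose that the block of a probe
misses the supports of all $h_x$, $x\in\Xi$. Then the probe commutes
with everything else in its window and adds up to (\ref{target}), which
is a product of one-column operators. All other probes lie in
$\overline\Xi$. It follows that $w_\Xi$ acts only on the tensor factors
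in $\overline\Xi$ and depends only on the noise and the matrices
$\Gamma$ there. It also follows that $w_{\Xi\cup\Xi'}=w_\Xi w_{\Xi'}$
when $\overline\Xi\cap\overline{\Xi'}=\varnothing$. If
$\Xi\ne\varnothing$ and $Q$ is trivial on $\overline\Xi$, the two
propagators cancel order by order, so $w_\Xi(Q)=0$.

For $O=\sum O_QQ$ let $\|O\|_1=\sum|O_Q|$. In the corresponding
operator norm $\|w_\Xi\|_1\le(C\delta)^{|\Xi|}$. For an arc $\gamma$
let $w_\gamma$ be the sum of $w_\Xi$ over the sets $\Xi$ that do not
split as above and have $\overline\Xi=\gamma$. Then $R$ is the operator
$R_\Lambda$ of Lemma 2, with $\Lambda$ the whole chain, and
$\|w_\gamma\|_1\le(C\delta^{1/(4\rho+3)})^{|\gamma|}$. We choose
$\delta=\lambda^{-C}$ so that
\begin{equation}\label{small}
\sum_{\gamma\ni x}(2\lambda)^{|\gamma|}\|w_\gamma\|_1\le\tfrac12.
\end{equation}

{\it Inversion.} Let $d(Q)$ be the least $j\ge0$ with
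$\supp Q\subset D+j$, and let
$\|O\|_\lambda=\sum|O_Q|\lambda^{d(Q)}$. Since $w_\gamma$ annihilates
the strings that are trivial on $\gamma$, it increases $d$ by at most
$|\gamma|$. By (\ref{small}), Lemma 2 applies in both norms. Put
$O=R_{D+N}^{-1}P$. This operator is supported in $D+N$, depends only on
the data there, and satisfies $\|O\|_\lambda\le2^{|D+N|}$. The noise
operator $\sT=\sum_QO_Q(\xi)\sT_Q$ has the required norm, and
$\sT K=R(O)K$.

To estimate $R(O)-P=(R-R_{D+N})O$, add the remaining columns one at a
time, in the order of their distance $j$ from $D$. By (\ref{rec}),
adding a column $x$ contributes
$\sum_{x\in\gamma\subset\Lambda}R_{\Lambda\setminus\gamma}w_\gamma O$
with $\Lambda\subset D+j$. Only strings meeting $\gamma$ contribute to
$w_\gamma O$, and they have $d(Q)\ge j-|\gamma|$. By (\ref{small}) the
contribution has $\|\cdot\|_1$-norm at most $4^{|D+j|}\lambda^{-j}$.
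There are at most four columns at distance $j$, and
$|D+j|\le|D|+4j$. This gives the bound on $\sE_j$.
\end{proof}

Lemma 3 cannot be iterated directly, because each new column gains a
factor $\lambda^{-1}$ but costs $\lambda^C$. The way out is that an arc
has only two ends. We use a large $\lambda$ near the ends, to cut the
arc out of the chain, and $\lambda=2$ inside it.

\begin{lemma}
There are constants $C,c$ such that for every string $P$ on an arc $I$
$$PK=\sum_{I'\supset I}\sT_{I'}K,\qquad
\sum_{I'}128^{|I'|}\|\sT_{I'}\|\le Cc^{|I|},$$
where $I'$ runs over arcs and $\sT_{I'}$ is a noise operator on $I'$.
\end{lemma}

\begin{proof}
Let $n=|I|$, and let $K^I$ be the propagator with the bonds between $I$
and its complement removed. It is a tensor product. Lemma 3 with
$\lambda=2$, applied to the chain $I$ alone, gives a noise operator
$\sT_0$ on $I$ with
\begin{equation}\label{inner}
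PK^I=\sT_0K^I,\qquad\|\sT_0\|\le c_1^n.
\end{equation}
If $I$ is the whole chain, we are done.

Otherwise consider series $\sE=\sum_j\sE_j$ with $\sE_j$ on $I+j$, and
put $|\sE|_\mu=\sum_j\mu^j|\sE_j|$. This is submultiplicative for
$\mu\ge1$. We claim that there is $\kappa$, {\it independent of $\mu$},
such that for all large $\mu$ and all $\epsilon\le\epsilon_0(\mu)$
\begin{equation}\label{cut}
K=(\sT+\sE)K^I,\qquad|\sT|_\mu\le\epsilon^{-\kappa},\quad
|\sE|_\mu\le\epsilon,
\end{equation}
with $\sT$ a noise operator. The same holds with $K$ and $K^I$
exchanged.

Indeed, Lemma 1 with $O={\bf1}$, used once for each removed bond, gives
$K=\sG K^I$ and $K^I=\sG'K$. Here $\sG=\sum\sG_j$, the term $\sG_j$ is
an expression on the $j$-neighborhood of the removed bonds, and
$\sum\mu^j|\sG_j|\le C(\mu)$ for every $\mu$. The same is true of
$\sG'$. For large $M$, depending on $\mu$, the terms with $j>M$
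contribute at most $\frac12\mu^{-M}$ to $|\sG|_\mu$. The other terms
have total size at most $C$ and are supported in one or two arcs with
at most $4M+4$ columns in all. Apply Lemma 3 for $K^I$ to their
strings, with $N=M$ and $\lambda=\mu^4$. The resulting noise operator
has $|\sT|_\mu\le\mu^{CM}$. The errors contribute at most
$\sum_{j>M}C^j\mu^{2j}\mu^{-4j}\le\frac12\mu^{-M}$ if $\mu$ is large.
This proves (\ref{cut}), and the exchanged version is proved in the
same way.

Use (\ref{cut}) with accuracy $\epsilon$, then (\ref{inner}), and then
$K^I=(\sT'+\sE')K$ with accuracy $\epsilon'$. We get
\begin{equation}\label{step}
PK=\sT\sT_0\sT'K+\bigl(P\sE\sG'+\sT\sT_0\sE'\bigr)K.
\end{equation}
Choose $\epsilon=\epsilon(\mu)$ so that $|\sE|_\mu|\sG'|_\mu\le\frac14$,
and then $\epsilon'=\frac14\min\{\epsilon_0,\epsilon^\kappa\}c_1^{-n}$.
The bracket in (\ref{step}) has $|\cdot|_\mu\le\frac12$, and
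$$|\sT\sT_0\sT'|_\mu\le C(\mu)c_2^n,\qquad c_2=c_1^{1+\kappa}.$$
Since $c_2$ does not depend on $\mu$, we can now fix $\mu\ge c^2$,
where $c=128c_2$.

Give a noise operator on an arc $I'$ the weight $128^{|I'|}$, as in the
statement. The first term of (\ref{step}) then has total weighted norm
at most $C(\mu)c^n$. Give a string on an arc of $n'$ columns the weight
$c^{n'}$. Since $|I+j|\le n+2j$, the bracket has total weighted size at
most $\frac12c^n$. Apply (\ref{step}), or (\ref{inner}) if the arc is
the whole chain, to each string in the bracket, and repeat. The
remainder is halved at every step, and the noise operators form a
series of total weighted norm at most $2C(\mu)c^n$.
\end{proof}

We can now prove that (\ref{phi}) is completely positive. Fix
$b\in SU(2)^L$ and let $K=K[h(b)]$. Let $\omega=(a_x,A_x)_x$, where
$a_x\in\supp\nu$ and $A_x$ is an operator on $V_x$ with
$\|A_x-{\bf1}\|\le C\sigma$. Put $K^\omega=(\otimes_xA_x)K[h(ba)]$. By
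(\ref{ito}), $\Phi X$ is the average of $K^\omega X(K^{\omega'})^*$
over the noise and over the independent pairs
\begin{align*}
\omega_x&=\bigl(a_x,\ \pi_x(a'_x)({\bf1}+2\sigma\theta_xO_x)\bigr),\\
\omega'_x&=\bigl(a_x^{-1},\ \pi_x(a'_x)^{-1}
({\bf1}+2\sigma(1-\theta_x)O_x)\bigr),
\end{align*}
where $\theta_x\in\{0,1\}$ is a fair bit. The law of each pair is
invariant under the exchange of $\omega_x$ and $\omega_x'$.

Consider the path $K_u=K[h(ba^u)]$, $0\le u\le1$. By Duhamel's formula,
$$\partial_uK_u=-\sum_x\int_0^1K_u(1,t)\,(\partial_uh_x)\,
K_u(1,t)^{-1}dt\;K_u,\qquad\|\partial_uh_x\|\le C\sigma.$$
Lemma 1 expands each summand in expressions whose sizes decay faster
than exponentially. Lemma 4 replaces their strings by noise operators.
Thus $\partial_uK_u=\sum_I\sT_I(u)K_u$, where $\sT_I(u)$ is a noise
operator on the arc $I$, depends only on the $\omega_x$ with $x\in I$,
and satisfies
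\begin{equation}\label{gen}
\|\sT_I\|\le C\sigma\,64^{-|I|}.
\end{equation}
Similarly, $(\sum_x\log A_x)K=\sT K$, where $\sT$ is a sum of terms
obeying (\ref{gen}). Since noise operators commute with the $A_x$, this
gives $(\otimes A_x)K=e^{\sT}K$. Altogether $K^\omega=M(\omega)K$, where
$M(\omega)$ is a product of two time-ordered exponentials with
generators obeying (\ref{gen}).

Let $\mathsf Q$ be the average of $M(\omega')^*M(\omega)$. Expand the
exponentials and split the arcs occurring in each term into connected
families of overlapping arcs. Families with disjoint unions commute and
are independent. Hence $\mathsf Q$ has the form of Lemma 2, with
$w_\gamma$ the averaged sum of the connected terms whose union is the
arc $\gamma$. By the exchange symmetry $w_\gamma$ is self-adjoint. The
lengths of the arcs in such a term add up to at least $|\gamma|$, so by
(\ref{gen})
$$\|w_\gamma\|\le8^{-|\gamma|}\Bigl(\prod_{I\subset\gamma}
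\bigl(1+C\sigma8^{-|I|}\bigr)-1\Bigr)
\le8^{-|\gamma|}\bigl(e^{C'\sigma|\gamma|}-1\bigr).$$
For small $\sigma$ Lemma 2 gives $\mathsf Q\ge0$. For every linear
functional $\ell$ on $\End\mh$, the average of
$\overline{\ell(K^{\omega'})}\,\ell(K^\omega)$ equals
$\langle\ell(K),\mathsf Q\,\ell(K)\rangle_{\mathcal N}\ge0$. This says
that the Choi matrix of $\Phi$ is positive, and Theorem 1 is proved.

\section{Proof of Theorem 2}

Fix a gauge field $B$. Consider classical spins $g_z\in SU(2)$ on the
torus, with the Hamiltonian
$$\sH=\sum_eV_e,\qquad V_e=-\log p(g_{z'}B_eg_z^{-1}),\quad e=(z,z').$$
Let $\langle\cdot\rangle_B$ be the Gibbs expectation and $Z_B$ the
partition function. Let $L^a_z$ be the vector fields generating left
multiplication of $g_z$, normalized by $[L_z^1,L_z^2]=L_z^3$ and cyclic
permutations. Each $V_e$ is invariant under global rotations
$g_z\mapsto vg_z$. Its derivatives up to order four along the $L_z^a$
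are bounded uniformly in $B$. Distances are taken in the sup-norm.

\begin{lemma}
Let $F$ be a smooth function of $g_o$ and $g_{o'}$ with $L^3_oF=\pm iF$,
and let $R=\min\{\dist(o,o'),L,\beta\}\ge1$. Then
$|\langle F\rangle_B|\le C_kR^{-k}\sup|F|$ for every $k$, uniformly in
$B$.
\end{lemma}

The theorem follows at once. By rotation invariance it is enough to
consider $\langle S^+(o)\widetilde S^-(o')\rangle$. Let
$F_B(g)=\widehat W^{+-}(B^g)$. By Theorem 1 this function satisfies the
hypothesis of the lemma, and $|F_B|\le CW(B)$. By invariance of the
Haar measure,
$$\langle S^+(o)\widetilde S^-(o')\rangle
=\int Z_B\langle F_B\rangle_B\,dB,\qquad\int Z_BW(B)\,dB=1.$$

\begin{proof}[Proof of Lemma 5]
Put $o$ at the origin. For a real function $\phi$ on the torus let
$$L^a(\phi)=\sum_z\phi(z)L^a_z,\qquad L^a=L^a(1),\qquad
X^a(\phi)=L^a(\phi)\sH.$$
If $f$ depends only on the two spins of an edge $e=(z,z')$, then
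\begin{equation}\label{edge}
L^a(\phi)f=\phi(z)L^af+\nabla_e\phi\,L^a_{z'}f,\qquad
\nabla_e\phi=\phi(z')-\phi(z).
\end{equation}
In particular $X^a(\phi)=\sum_e\nabla_e\phi\,j^a_e$, where
$j^a_e=L^a_{z'}V_e$. Under global rotations $j_e$ and $X(\phi)$ are
vectors.

Fix an integer $n$ and a radius $r$ with $10^{n+1}\le r\le R/12$. Let
$E$ be the Gibbs expectation reweighted by any continuous, non-negative,
rotation invariant function of the spins in the box $|z|\le r$. Let
$\|\cdot\|$ be the norm of $L^2(E)$. If $\phi$ is constant on this box,
integration by parts gives
\begin{equation}\label{ibp}
E\bigl(L^a(\phi)f\bigr)=E\bigl(X^a(\phi)f\bigr),\qquad
\text{in particular}\quad E(L^af)=0.
\end{equation}
Since $L^aj_e^a=0$, (\ref{edge}) gives
$|L^a(\phi)X^a(\phi)|\le C\|\nabla\phi\|_{\ell^2}^2$. Using (\ref{ibp})
with $f=X^a(\phi)$ and $f=X^a(\phi)^3$, we find
\begin{equation}\label{mom}
\|X^a(\phi)\|\le C\|\nabla\phi\|_{\ell^2},\qquad
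E\bigl(X^a(\phi)^4\bigr)\le C\|\nabla\phi\|_{\ell^2}^4.
\end{equation}

Let $\theta=1$ for $|z|\le2r$ and $\theta=0$ for $|z|\ge3r$, with
$\theta$ linear in $|z|$ in between. For a scale
$l\in\{10,10^2,\ldots,10^n\}$ and $c\in l\zz^2$, put
$$\phi_c(z)=\prod_{i=1,2}\bigl(1-|z_i-c_i|/l\bigr)_+,\qquad
\psi_c=(\theta-\theta(c))\eta_c.$$
Here $\eta_c=1$ for $|z-c|\le2l$ and $\eta_c=0$ for $|z-c|\ge3l$, with
$\eta_c$ linear in $|z-c|$ in between. The $\phi_c$ form a partition of
unity. Only $O(r^2/l^2)$ of the $\psi_c$ are non-zero. For these $c$,
all edges meeting the supports of $\phi_c$ and $\psi_c$ lie in the
annulus $r<|z|<4r$. We have $\|\nabla\theta\|_{\ell^2}\le C$,
$\|\nabla\phi_c\|_{\ell^2}\le C$ and
$\|\nabla\psi_c\|_{\ell^2}\le Cl/r$. Define
$$Y_l=\sum_cX^1(\phi_c)X^2(\psi_c),\qquad
\mathcal K_l=\sum_cL^2(\psi_c)L^1(\phi_c),$$
$$D_c=L^1(\phi_c)X^2(\psi_c),\qquad N_c=X^1(\phi_c)X^2(\psi_c)-D_c.$$
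Two uses of (\ref{ibp}) give
\begin{equation}\label{null}
E(N_cf)=E\bigl(L^2(\psi_c)L^1(\phi_c)f\bigr).
\end{equation}
On the edges meeting $\supp\phi_c$ we have $\nabla\psi_c=\nabla\theta$.
Therefore $\sum_cD_c=L^1X^2(\theta)=X^3(\theta)$, and
\begin{equation}\label{key}
E(Y_lf)=E\bigl(X^3(\theta)f\bigr)+E(\mathcal K_lf).
\end{equation}
We show that the $Y_l$ are bounded and mutually orthogonal.

{\it Boundedness.} By (\ref{mom}),
$\|X^1(\phi_c)X^2(\psi_c)\|\le Cl/r$. By (\ref{null}),
$$E(N_cD_c)=\sum_e\nabla_e\psi_c\;
E\bigl(L^2(\psi_c)L^1(\phi_c)L^1(\phi_c)j_e^2\bigr).$$
By (\ref{edge}) and (\ref{ibp}), each expectation here is
$O(|\nabla_e\psi_c|)$. Hence
$\|D_c\|^2\le C(l/r)\|D_c\|+Cl^2/r^2$, and so $\|N_c\|\le Cl/r$. By
(\ref{null}), $N_c$ and $N_{c'}$ are orthogonal when $|c-c'|>5l$. Thus
$\|\sum_cN_c\|\le C$ and $\|Y_l\|\le C$.

{\it Orthogonality.} Let $f$ depend only on the spins of one edge. If
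$\phi_c$ is non-zero on this edge, then $\psi_c=\theta-\theta(c)$ on
it. So $E(\mathcal K_lf)=E(L^2(\theta)L^1f)$ by (\ref{ibp}). Summing
over edges and using $L^1X^3(\theta)=-X^2(\theta)$, we get
$$E\bigl(\mathcal K_lX^3(\theta)\bigr)=-\|X^2(\theta)\|^2
=-\|X^3(\theta)\|^2.$$
By (\ref{key}), $Y_l$ is orthogonal to $X^3(\theta)$, for every $l$.

Now let $l'\ge10l$, and mark the functions at scale $l'$ by primes. By
(\ref{key}), $E(Y_lY_{l'})=E(\mathcal K_lY_{l'})$. We have
$$Y_{l'}=\sum_{e,e'}q(e,e')j^1_ej^2_{e'},\qquad
q(e,e')=\sum_c\nabla_e\phi'_c\,\nabla_{e'}\psi'_c.$$
If $\dist(e,e')<l'$, then
$q(e,e')=\nabla_{e'}\theta\sum_c\nabla_e\phi'_c=0$. A single term of
$\mathcal K_l$ involves a set of diameter less than $6l$, so it cannot
differentiate both factors $j_e^1,j_{e'}^2$. Therefore
$$\mathcal K_lY_{l'}=\sum_e(\mathcal K_lj_e^1)X^2(\chi_e)
+\sum_{e'}X^1(\widetilde\chi_{e'})(\mathcal K_lj^2_{e'}),$$
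where $\chi_e=\sum_c(\nabla_e\phi'_c)\psi'_c$ and
$\widetilde\chi_{e'}=\sum_c(\nabla_{e'}\psi'_c)\phi'_c$. These functions
are supported in the annulus, and
$\nabla_e\chi_e=\nabla_e\widetilde\chi_e=q(e,e)=0$. Since
$\mathcal K_lj_e^a$ depends only on the spins of $e$, each term has
zero expectation by (\ref{ibp}) and (\ref{edge}). Thus
$E(Y_lY_{l'})=0$.

It follows that $\|n^{-1}\sum_lY_l\|^2\le C/n$. Consider the vector
$${\bf Y}=\frac1{2n}\sum_l\sum_cX(\phi_c)\times X(\psi_c),$$
which depends only on the spins in the annulus. By rotation invariance,
\begin{equation}\label{ysmall}E|{\bf Y}|^2\le C/n.\end{equation}
If $f$ does not depend on the spins in the annulus, then (\ref{key}),
and the same identity with the indices $1,2$ exchanged, give
\begin{equation}\label{move}
E\bigl(L^3(\theta)f\bigr)=E({\bf Y}^3f),
\end{equation}
where ${\bf Y}^3$ is the third component.

Take the radii $r_i=4^i10^{n+1}\le R/12$, $i=0,\ldots,M-1$, with the
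corresponding $\theta_i,{\bf Y}_i$. The function
$f_i=F\,{\bf Y}_0^3\cdots{\bf Y}^3_{i-1}$ does not depend on the spins
in the $i$-th annulus, and $L^3(\theta_i)f_i=\pm\sqrt{-1}f_i$. By
(\ref{move}), $|\langle f_i\rangle_B|=|\langle f_{i+1}\rangle_B|$. Hence
$$|\langle F\rangle_B|\le\sup|F|\,
\Bigl\langle\prod_{i<M}|{\bf Y}_i|^2\Bigr\rangle_B^{1/2}
\le(C/n)^{M/2}\sup|F|.$$
In the last step we used (\ref{ysmall}) repeatedly, starting from the
outermost annulus, with the product of the inner factors as the weight.
Choose $n$ so that $C/n\le4^{-2k}$. Since $4^M\ge c(n)R$ for the
largest possible $M$, the lemma follows.
\end{proof}

\section{Proof of Theorem 3}

A polynomial is {\it stable} if it does not vanish when all its
variables lie in the open upper half-plane. By Hurwitz's theorem, a
non-zero locally uniform limit of stable polynomials is stable. Setting
a variable to zero, or differentiating in it, gives a stable polynomial
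or zero. The following inequality is from \cite{ALOVV}; we recall the
proof.

\begin{lemma}
Let $\sum_A\mu(A)\prod_{i\in A}x_i$ be homogeneous and stable, with
$\mu\ge0$. For any sets $A,A'$ and any $i\in A\setminus A'$,
$$\sqrt{\mu(A)\mu(A')}\le\sum_{j\in A'\setminus A}
\sqrt{\mu(A-i+j)\,\mu(A'+i-j)}.$$
\end{lemma}

\begin{proof}
Assume that the left-hand side is positive. Differentiate in the
variables of $A\cap A'$ and set those outside $A\cup A'$ to zero. This
reduces the problem to the case of complementary $A,A'$. By
homogeneity, the polynomial has no zeros with all variables in the
right half-plane. Inverting the variables in $A$, we see that the same
holds for $\sum_U\mu(U)\prod_{j\in U\triangle A}x_j$.

Put $x_i=1$, $x_j=t$ for $j\in A-i$, and $x_j=\delta_jt$ for $j\in A'$,
where $\delta_j>0$. We obtain a real polynomial $\sum a_kt^k$ of odd
degree $d=2|A|-1$, whose roots $-r_k\ne0$ satisfy
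$\mathrm{Re}\,r_k\ge0$. One root is real, so
$a_1a_{d-1}/(a_0a_d)=(\sum r_k^{-1})(\sum r_k)\ge1$. This reads
$$\mu(A)\mu(A')\le\Bigl(\sum_j\delta_j\,\mu(A-i+j)\Bigr)
\Bigl(\sum_j\delta_j^{-1}\mu(A'+i-j)\Bigr).$$
It remains to minimize over the $\delta_j$.
\end{proof}

Consider a spin-$s$ Heisenberg antiferromagnet on a finite connected
bipartite graph with sublattices of equal size. By the Lieb--Mattis
theorem \cite{LM}, its ground state $\Omega$ is a non-degenerate
singlet. After Marshall's change of signs on one sublattice, $\Omega$
has strictly positive amplitudes on all configurations with $S^3=0$.
Let $E_0$ be its energy and $\Delta$ the gap above it, and put
$$G_t(u,v)=|\langle S_v^+\Omega,e^{-t(H-E_0)}S_u^+\Omega\rangle|.$$

\begin{lemma}
For every $t>0$ we have
$e^{-t\Delta/2}\le\max_u\sum_v\sqrt{G_t(u,v)}$.
\end{lemma}

\begin{proof}
Write each spin as the symmetrized sum of $2s$ spins $\frac12$, and let
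$\Pi$ be the symmetrizing projection. Make Marshall's change of signs.
Label configurations by the set $A$ of up spins, and identify a vector
$\chi$ with the polynomial $\sum_A\chi(A)x^A$. The operator
$T_t=\Pi e^{-t(H-E_0)}$ has non-negative entries and preserves $|A|$.

We first check that $T_t$ maps stable polynomials to stable polynomials
or zero. Up to positive factors, $T_t$ is a limit of products of
invertible two-spin operators of two kinds. The first is
${\bf1}+\lambda P$, where $\lambda\ge0$ and $P$ is the singlet
projection. The second is $\frac34{\bf1}+\frac14\mathrm{Swap}$. By the
theorem of Borcea and Br\"and\'en \cite[Theorem 1.1]{BB}, a linear map
on multi-affine polynomials has the required property if it maps
$\prod(x_i+y_i)$ to a polynomial stable in $(x,y)$. For our operators
the non-trivial factor of this image is
$$x_1x_2+y_1y_2+a(x_1y_2+x_2y_1)+b(x_1y_1+x_2y_2),$$
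with $(a,b)=(1+\lambda/2,\lambda/2)$ or $(\frac34,\frac14)$. Of the
eigenvalues $1\pm(a+b)$ and $-1\pm(a-b)$ of its Hessian, exactly one is
positive. A zero $u+iv$ with all $v_k>0$ would make the form positive
definite on the plane spanned by $u,v$, which is impossible. So the
form is stable. It follows that $\Omega$, being a limit of multiples of
$T_tx^A$, is stable. It also follows that
\begin{equation}\label{symb}
\sum_{A,A'}T_t(A,A')\,x^Ay^{(A')^c}
\end{equation}
is stable.

Let $\Delta_+$ be the lowest energy of $H-E_0$ in the sector $S^3=1$.
Let $\Omega_+\ge0$ be a corresponding normalized eigenvector in the
range of $\Pi$. Denote by $\sigma_j^+$ the raising operators of the
spins $\frac12$, and put
$m_j=\langle\Omega_+,\sigma_j^+\Omega\rangle\ge0$. Choose $i$
maximizing $m_i$; then $m_i>0$.

With one extra variable $z$, the polynomial $(z+\sigma_i^+)\Omega$ is
stable. Indeed, it equals $z+x_i$ times $\Omega$ evaluated with $x_i$
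replaced by $(z^{-1}+x_i^{-1})^{-1}$. Applying $T_t$, we see that
$z\Omega+\varphi$ is stable, where $\varphi=T_t\sigma_i^+\Omega$. Lemma
6, with the extra variable as the exchanged element, gives
$$\sqrt{\Omega(A)\varphi(A')}\le\sum_{j\in A'\setminus A}
\sqrt{\varphi(A+j)\,\Omega(A'-j)}.$$
Multiply by $\sqrt{\Omega(A)\Omega_+(A')}$ and take the $\ell^2$ norm in
$(A,A')$. By the triangle inequality,
$$\bigl(e^{-t\Delta_+}m_i\bigr)^{1/2}
=\langle\Omega_+,\varphi\rangle^{1/2}
\le\sum_j\langle\sigma_j^+\Omega,\varphi\rangle^{1/2}m_j^{1/2}.$$
If $i$ belongs to the site $u$ and $j$ to the site $v$, then
$\langle\sigma_j^+\Omega,\varphi\rangle=G_t(u,v)/(2s)^2$. Since
$m_j\le m_i$, we have proved the lemma with $\Delta_+$ in place of
$\Delta$.

It remains to show that $\Delta\ge\Delta_+$. All multiplets have integer
spin, so there is a real normalized eigenvector $\chi\perp\Omega$ with
$S^3=0$ and energy $E_0+\Delta$. The ratio $\chi/\Omega$ is not
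constant. Hence it takes different values on two sets $A$ and
$A'=A-a+a'$. Apply Lemma 6 to the coefficients $T_t(A,A)$ and
$T_t(A',A')$ of (\ref{symb}), with $x_a$ as the exchanged element. There
are two terms on the right, and we get
\begin{align*}
\sqrt{T_t(A,A)T_t(A',A')}-T_t(A,A')
&\le\sqrt{T_t(A\cup A',A\cup A')\,T_t(A\cap A',A\cap A')}\\
&\le e^{-t\Delta_+}.
\end{align*}
All entries of $T_t$ are at most $1$, so
$T_t(A,A)T_t(A',A')-T_t(A,A')^2\le2e^{-t\Delta_+}$. On the other hand,
by the spectral decomposition and the Cauchy--Binet formula, this
determinant is at least
$$e^{-t\Delta}\bigl(\Omega(A)\chi(A')-\Omega(A')\chi(A)\bigr)^2.$$
Letting $t\to\infty$, we obtain $\Delta\ge\Delta_+$.
\end{proof}

We now return to the ladder. An open ladder is a decoupled part of an
even ring with some zero couplings, so we may assume that $L$ is even.
Then the ladder is bipartite, and the mirror exchanges the sublattices.

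Suppose first that all $J^\parallel_{x,i}>0$, so that the ladder is
connected. Let $\beta\to\infty$ in Theorem 2, with $k=4$. For integer
$1\le t\le L$, and for sites $u,v$ in columns at distance $d$, we get
$G_t(u,v)\le C\max\{t,d\}^{-4}$. Hence
$$\max_u\sum_v\sqrt{G_t(u,v)}\le C'/t.$$
Fix an integer $t_0\ge2C'$. By Lemma 7,
$$\Delta\ge\frac{2\ln2}{t_0}\qquad\text{for all }L\ge t_0.$$
The difference of the two lowest eigenvalues is continuous in the
couplings, so this bound holds also when some $J^\parallel_{x,i}$
vanish.

Let now $L<t_0$. For all values of $J^\parallel$, each connected
component of the ladder consists of whole columns, and so has a
non-degenerate ground state by \cite{LM}. The gap is thus a positive
continuous function on a compact set of couplings. This completes the
proof of 1).

A finite range bounded interaction with a non-degenerate, uniformly
gapped ground state has uniformly exponentially decaying truncated
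correlations \cite{HK,NS}. This gives 2). For 3), multiply
$J^\parallel$ by $u\in[0,1]$. By 1), the open ladders are gapped
uniformly in $u$ and in their length. Along such a path, the sets of
thermodynamic limits of the ground states at the two endpoints are
related by a quasi-local automorphism \cite{BMNS}. At $u=0$ this set
consists of the single product state, and 3) follows.

\end{document}
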